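\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NSPACE}{\mathsf{NSPACE}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hH}{\widehat H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pa}[1]{\langle #1\rangle}

\begin{document}
\title[Equations in virtually free groups are in NP]{Twisted equations in free groups and equations in virtually free groups are in NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diekert and Elder showed that equations in a finitely generated virtually free group can be solved in $\PSPACE$, using twisted equations. We prove that every solvable system of twisted equations over a free group has a solution of singly exponential length, and that solvability is in $\NP$. This settles, for free groups, the conjecture that solving equations is $\NP$-complete.

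In a second part we obtain the same two bounds for systems of equations in every virtually free group, with constraints in a fixed finite quotient, and in every hyperbolic group. For free groups we also admit inequations, so the existential theory of a nontrivial free group is $\NP$-complete. The conjecture for free monoids remains open.
\end{abstract}
\maketitle

\section*{Introduction}
Fix a finitely generated group $G$. Its \emph{Diophantine problem} asks whether a given finite system of equations with constants from $G$ has a solution in $G$.

Makanin \cite{Mak} proved decidability for free groups. Building on Plandowski's algorithm for free monoids \cite{Pla}, Guti\'errez \cite{Gut} placed the problem in $\PSPACE$; see \cite{DGH} for rational constraints. Virtually free groups were shown to be decidable in \cite{LS,DG}, and hyperbolic groups in \cite{RS,DG}. Torsion leads to \emph{twisted} equations, where a finite group of automorphisms acts on the unknowns. Diekert and Elder \cite{DE} described the solution sets of twisted word equations as EDT0L languages computable in $\PSPACE$. They deduced the bound $\NSPACE(n^2\log n)$ for virtually free groups with small constraints, and Ciobanu and Elder \cite{CE} obtained $\NSPACE(n^4\log n)$ for hyperbolic groups. The bounds on shortest solutions which come with these algorithms are doubly exponential.

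Since the work of Plandowski and Rytter \cite{PR} it has been conjectured that the problem is $\NP$-complete for free monoids and free groups. They showed that a singly exponential bound on shortest solutions would suffice. Diekert, Kharlampovich and Mohajeri Moghaddam \cite{DKM} developed this into a program for the existential theory of free and hyperbolic groups. Membership in $\NP$ was known for quadratic equations in free and in torsion-free hyperbolic groups \cite{KLMT,KMTV}; see \cite{LM} for the length of their solutions. For twisted equations, the recent algorithm of \cite{DFNT} gives $\PSPACE$ in the quadratic case.

We prove the exponential bound for arbitrary systems of twisted equations over free groups (Theorem~\ref{thm:main}). It follows that the Diophantine problem is in $\NP$ for every virtually free group (Theorem~\ref{thm:vf}) and every hyperbolic group (Corollary~\ref{cor:hyp}). For free groups the result extends to the full existential theory (Theorem~\ref{thm:ineq}). Exponential length cannot be avoided, as the system $X_0=a$, $X_{i+1}=X_i^2$ shows, and $\NP$-hardness holds in nonabelian free groups by \cite{KLMT}.

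The results have limits. We improve the bound of \cite{DE} for deciding solvability, and say nothing new about the EDT0L description. We do not treat general rational constraints; if these are part of the input, the problem is $\PSPACE$-complete \cite{DGH}. We treat inequations only in free groups. Finally, the proof introduces cancellation, so it does not apply to free monoids.

Several ideas are borrowed. Lemma~\ref{lem:cuts} adapts \cite{PR}, and Lemma~\ref{lem:period} adapts \cite{KP}. Rauzy graphs and special factors are standard tools \cite{Cas}. Splitting a system into a collapsible and a quadratic part, and then shortening, follows Makanin's method and the Rips machine \cite{BF}. Our count of cycles is a discrete relative of Gaboriau's independent generators \cite{Gab}. The packets in Section~\ref{sec:quad} come from the Conway--Parker argument \cite{FV}. The new steps are to find, within an exponential range of scales, a system of linear size with almost no cycles, and to solve its quadratic part efficiently in the presence of twisting.

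\section{Organization of the paper}
\subsection{The overall structure}
The first part, Sections~\ref{sec:prel}--\ref{sec:all}, proves Theorem~\ref{thm:main}. Suppose that a minimal solution is very long. Section~\ref{sec:few} rewrites the system at a well-chosen scale, so that its equations identify letters with almost no redundancy. Section~\ref{sec:all} removes equations in which a long variable occurs for the only time, and shows that what remains is quadratic. By Section~\ref{sec:quad} it has a short solution, and this contradicts minimality. The second part, Sections~\ref{sec:vf}--\ref{sec:sl}, contains the applications.

\subsection{Technical details}
Groups and graphs are fixed. Constants in $O(\cdot)$ and the polynomials denoted by $\poly(\cdot)$ may depend on them. The first part uses only the cut-and-paste classification of surfaces and two facts about compression.

\section{Preliminaries}\label{sec:prel}
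\subsection{Words and compression}
The \emph{points} of a word $w$ are $0,\dots,|w|$, and $w[i,j]$ is the factor between the points $i$ and $j$. A straight-line program (SLP) is a grammar generating a single word. An \emph{interval grammar} may also use factors of previously defined words. An interval grammar can be converted into an SLP in polynomial time (Hagenah), and triviality in a free group of a word given by an SLP is decidable in polynomial time (Lohrey). Proofs of both facts are in \cite{DKM}.

\subsection{Graphs with a group action}
Let $\Gamma$ be a finite graph with edge set $A$ and edge reversal $e\mapsto\ov e\ne e$. Let a finite group $H$ act on $\Gamma$ with $f(e)\neq\ov e$ for all $f\in H$ and $e\in A$. A path is \emph{reduced} if it has no factor $e\ov e$. The group $\hH=H\times\Z/2\Z$ acts on paths, the second factor by reversal. Elements of $\hH\setminus H$ are called \emph{reversing}. They fix no path of odd length. Put $\rho=2|A|+2$.

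\begin{lemma}\label{lem:star}
There is an $\hH$-equivariant map $p\mapsto p^*$ on reduced paths which preserves the endpoints and the first and last edge, such that $|p^*|\le\rho$, and $p^*=p$ if $|p|\le\rho$.
\end{lemma}
\begin{proof}
For one $p$ in each orbit with $|p|>\rho$ we need a suitable $p^*$ fixed by the stabilizer of $p$. If this stabilizer lies in $H$, replace factors $eue$ by $e$ until no edge is repeated. Otherwise $p=q\,g(q)$ for a reversing $g$ which fixes $p$. Shorten $q$ to $q'$ in the same way and put $p^*=q'g(q')$.
\end{proof}

\section{Twisted equations}
\subsection{The initial setting}
A \emph{system} has a finite $\hH$-set $\cX$ of variables, each with an initial and a terminal vertex, compatibly with the action. It has an $\hH$-invariant family of equations $U=V$, where $U,V$ are composable words over $\cX\cup A$ with the same endpoints. A \emph{solution} is an equivariant map $\sigma$ from $\cX$ to reduced paths with the prescribed endpoints, such that $\sigma(U)=\sigma(V)$ after free reduction. It is \emph{graphical} if in every equation both sides are already reduced.

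In an \emph{input system} the action on $\cX$ is free. We list one variable and one equation from each orbit, and the \emph{size} is the total length of this list. Thus the listed equations contain twisted variables $f(X)$ and $f(\ov X)$. If $\Gamma$ has one vertex, these are the twisted equations of \cite{DE}, read in the free group.

\subsection{The main result}
\begin{theorem}\label{thm:main}
Fix $\Gamma$ and $H$. Every solvable input system of size $n$ has a solution $\sigma$ with $|\sigma(X)|\le 2^{\poly(n)}$ for all $X$, whose values are generated by SLPs of size $\poly(n)$. In particular, solvability is in $\NP$.
\end{theorem}

\section{Preparation}
\subsection{Triangular systems and minimal solutions}
By adding variables for constants and prefixes, we may assume that all equations have the form $X=YZ$, and that some variables are \emph{rigid}: their values are prescribed paths of length at most one. Choose a solution of least total length. For each equation write $Y=PQ$, $Z=\ov QR$, $X=PR$ without cancellation, and replace the equation by these three, with new variables $P,Q,R$.

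We obtain a system $\cS$ of the same form, each solution of which solves the input system. It has a graphical solution $\sigma$ which is \emph{minimal} in the following sense:
\begin{quote}
no solution $\sigma'$, graphical or not, has $|\sigma'(X)|\le|\sigma(X)|$ for all $X$ with at least one strict inequality.
\end{quote}
Indeed, shortening a new variable would shorten an old one. From now on $n\ge2$ bounds the number of variables and of equations of $\cS$, counting all translates. It is linear in the input size. Put $N=\max_X|\sigma(X)|$. A \emph{factor} means a factor of some $\sigma(X)$.

\subsection{Pieces and cuts}
Consider a graphical solution of any system without constants, with an invariant set of variables declared rigid. Each equation \emph{links} the points, and the letters, which face each other on its two sides. A point is \emph{singular} if a chain of links joins it to an end of a variable or to a point of a rigid variable. The singular points divide the values of the variables into \emph{pieces}.

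\begin{lemma}\label{lem:pieces}
Replacing each piece $p$ by $p^*$ gives a graphical solution. It keeps the rigid values and the first and last edge of every value. Moreover, every piece is joined by a chain of links to the first piece of a variable or to a letter of a rigid variable.
\end{lemma}
\begin{proof}
The set of singular points is $\hH$-invariant, and the two sides of an equation have their singular points in the same places. So equations match pieces with pieces, and Lemma~\ref{lem:star} gives the first two claims. For the third, move the piece along a shortest chain which witnesses that its initial point is singular.
\end{proof}

Return to $\cS$. A \emph{cut} is an end of some $\sigma(X)$, or the point $|\sigma(Y)|$ of $\sigma(X)$ for an equation $X=YZ$. There are at most $3n$ cuts. Let $c(m)$ be the number of factors of length $m$, and $s(m)=c(m+1)-c(m)$.

\begin{lemma}\label{lem:cuts}
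Every factor of length $m\ge\rho$ has an occurrence containing a cut, possibly as an endpoint. Hence $c(m)\le6nm$. Moreover $s(m)\ge-n$, and every interval $[m_0,2m_0]$ with $m_0\ge\rho$ contains an even $m$ with $s(m)\le40n$.
\end{lemma}
\begin{proof}
By minimality and Lemma~\ref{lem:pieces}, all pieces have length at most $\rho$. So any occurrence of the factor contains a singular point. As long as it contains no cut, we can copy it along the next link in the chain of that point. This proves the first claim, and $c(m)\le3n(m+1)$.

Let $d(v)$ be the number of edges $e$ such that $ev$ is a factor. Then
\begin{equation}\label{eq:s}
s(m)=\sum_{|v|=m}(d(v)-1),
\end{equation}
where the sum is over factors. If $d(v)=0$, then $v$ is a prefix of some $\sigma(X)$, so $s(m)\ge-n$. The last claim follows by averaging, since the sum of $s(m)$ over $[m_0,2m_0]$ is at most $18nm_0$.
\end{proof}

For a cut $\gamma$ let $w_{\gamma,j}$ be the factor formed by the letters within distance $2^j$ of $\gamma$. If $2^j\ge\rho$, then $w_{\gamma,j+1}$ is a product of four words, each of which has length less than $\rho$ or is a factor of some $w_{\gamma',j}$. This is an interval grammar, so the values of $\sigma$ have SLPs of size $\poly(n,\log N)$. They can be guessed and checked. Hence Theorem~\ref{thm:main} follows once we show $N\le2^{\poly(n)}$.

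\subsection{Periods}
\begin{lemma}\label{lem:period}
There is $\beta=2^{O(n)}$ such that a factor with period $p$ has length at most $\beta p$.
\end{lemma}
\begin{proof}
A \emph{run} is a maximal occurrence of a factor with period $p$ and length at least $2p$. Distinct runs overlap in fewer than $p$ letters. So for each equation $X=YZ$ at most two runs of $\sigma(X)$ cross the cut. If such a run has length $l=l'+l''$, with $l'$ letters in $\sigma(Y)$, write down the equation $x_l=x_{l'}+x_{l''}$. Add an unknown for the length of a longest run. We get a homogeneous linear system in $m\le6n+1$ unknowns with the solution $x_l=l/p$.

By Carath\'eodory's theorem and Cramer's rule, this solution is a nonnegative combination of at most $m$ nonzero solutions in $\{0,\dots,3^m\}^m$. If some $l/p$ exceeds $\beta=3m3^m$, one coefficient exceeds $3$. So there is a nonzero solution $x$ in natural numbers with $3x_l\le l/p$ for all $l$. Put $x_l=0$ for all other lengths.

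From each run of length $l$ delete $x_lp$ consecutive letters, avoiding its first and last $p$ letters. The result does not depend on the place of deletion, so the operation is equivariant. It preserves reduced paths and their endpoints. By the linear equations it preserves each $X=YZ$. This contradicts minimality.
\end{proof}

\section{Quadratic systems}\label{sec:quad}
An input system is \emph{quadratic} if each listed variable occurs exactly twice in the listed equations, counting twisted and reversed occurrences.

\begin{proposition}\label{prop:quad}
If a quadratic system with $k$ listed variables and constants of total length $\ell$ has a graphical solution, then it has a solution in which all values have length at most $2^{\poly(k)}(\ell+1)$.
\end{proposition}

\subsection{States and slides}
We work in the following groupoid. An arrow from $u$ to $v$ is a pair $(p,f)$, where $f\in H$ and $p$ is a reduced path from $u$ to $f(v)$. The product is $(p,f)(p',f')=(p\,f(p'),ff')$, freely reduced. The arrow has \emph{length} $|p|$ and \emph{label} $(u,f,v)$. Labels form a finite groupoid, and an arrow of length zero is determined by its label. A twisted variable $f(X)$ is the product of $X$ with an arrow of length zero on each side.

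Turn each equation $U=V$ containing a variable into the cyclic word $UV^{-1}$. Replace the constant arrows between its variables by distinct \emph{coefficient letters}. There are $O(k)$ of them, with total length at most $\ell$.

In general, a \emph{state} is a family of cyclic words, the \emph{relators}, in which each variable occurs twice and each coefficient letter once, together with labels for the variables which make the relators composable. We identify states which differ by renaming or inverting variables, or by inverting relators. A solution assigns arrows with the given labels, such that all relators become trivial.

Let $x$ be a variable or its inverse, and let $xy$ or $yx$ occur in a relator, where $y\neq x^{\pm1}$ is a letter. A \emph{slide} takes this product as a new variable in place of $x$, with the induced label. It moves $y$ to the other occurrence of $x$. Slides are reversible. They give bijections between solutions which at most double the maximal length of a letter.

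Regard the relators as polygons and glue them along the variables. This gives a compact surface, which we may assume connected. Its boundary circles spell cyclic words in the coefficient letters. Slides change neither the surface nor these words.

We arrange that every boundary circle carries a single letter. If a circle spells $c_1\cdots c_m$, turn the $c_i$ into variables, keeping their labels. Add the relator $c_1\cdots c_mC^{-1}$, where $C$ is a new coefficient letter whose value is the old product.

A solution of the new state, with values $c_i'$, yields one of the old state. Put $g_P=(c_1\cdots c_i)^{-1}c_1'\cdots c_i'$ at the vertex $P$ following $c_i$, and $g_P=1$ at interior vertices. Replace the value $y$ of each letter from $P$ to $P'$ by $g_Py\,g_{P'}^{-1}$. This preserves labels and relators, turns $c_i'$ into $c_i$, and increases lengths by a factor $O(k)$.

\subsection{The diameter of the graph of states}
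\begin{lemma}\label{lem:diam}
Consider states with $O(k)$ letters, a connected surface, and one letter on each boundary circle. If two such states are joined by slides, then they are joined by $\poly(k)$ slides.
\end{lemma}
\begin{proof}
A state is in \emph{normal form} if one relator is a product of \emph{blocks} followed by at most one coefficient letter, and all other relators are single variables. The blocks are
\[x,\qquad xx,\qquad xyx^{-1}y^{-1},\qquad zC^{\pm1}z^{-1},\qquad zz^{-1},\]
where in the first case the other occurrence of $x$ is a relator by itself. Any letter can be passed through a block by at most four slides. This conjugates the block and does not change the letter.

Every state reaches a normal form by $\poly(k)$ slides, as in the classification of surfaces. First slide the contents of the other relators into one relator. Then extract the blocks $x$, the blocks $xx$, and one commutator for each linked pair. Finally extract innermost pairs $z\cdots z^{-1}$. Each of these encloses a whole boundary circle or nothing.

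The \emph{color} of a block consists of its shape and the labels of its letters. There are $O(1)$ colors. A \emph{packet} is a product of $|H|$ blocks of one color. Its label is an identity, so moving it past other blocks changes no color. While the unsorted part contains $|H|$ blocks of one color, move them unchanged to the front of that part, the leftmost first. Then order the packets by color. After $\poly(k)$ slides the state is \emph{sorted}: it consists of ordered packets, $O(1)$ further blocks, and at most one letter.

Fix a sorted state $v$ in the connected component under consideration. Partition the coefficient letters into $O(1)$ classes. Letters in packets of $v$ of the same color form one class, and every other letter forms its own class. Let $Y$ be the group of permutations of the letters which preserve the classes. Letters in one class have the same label, so $Y$ acts on the graph of states.

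Two adjacent blocks $zCz^{-1}$ and $z'C'z'^{-1}$ of one color can be exchanged by $O(1)$ slides without changing labels. Indeed, moving the second past the first multiplies the label of $z$ on the right by that of $C^{-1}$, and sliding $C$ once across $z$ restores it. The same holds for the exponent $-1$. Hence $v$ is joined to $\pi v$ by $O(k^2)$ slides for every $\pi\in Y$. In particular, $Y$ preserves the component.

Now add the class of the coefficient letter to the color of a block. There are still $O(1)$ colors, and every state is within $\poly(k)$ slides of a state sorted for these colors. Modulo $Y$, such a state is determined by the number of packets of each color and a bounded amount of further data. So the quotient of the component by $Y$ is a connected graph in which every vertex is within distance $\poly(k)$ of a set of $\poly(k)$ vertices. Therefore its diameter is $\poly(k)$. Thus every state of the component is within $\poly(k)$ slides of some $\pi v$, and hence of $v$.
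\end{proof}

\subsection{Proof of Proposition~\ref{prop:quad}}\label{sec:process}
By Lemma~\ref{lem:diam} it suffices to reach, by any number of slides, a state with a solution of length $2^{O(k)}(\ell+1)$. Initially the original variables are \emph{active} and all other letters are \emph{passive}. Let $\omega$ be $\rho$ plus the total length of all passive occurrences.

We maintain a solution and the following invariant. Each relator with an active letter has the form $UV^{-1}$, where no cancellation occurs in $U$ or in $V$ once their maximal passive subwords are evaluated. At the start this holds because the solution is graphical.

An active variable of length at most $\omega$ is declared passive. This at most triples $\omega$. If there is no such variable, choose a relator with an active letter. Both of its sides contain one. Moving the shorter passive prefix to the other side, we can write the sides as $cyU'$ and $xV'$, with $x,y$ active and $c$ a passive word. There are three cases.
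\begin{enumerate}
\item The value of $c$ has positive length. Substitute $x=cx'$ by sliding the letters of $c$.
\item It has length zero and $y\ne x^{\pm1}$. Substitute $x=cyx'$ if $|x|\ge|y|$, and $y=c^{-1}xy'$ otherwise.
\item It has length zero and $y=x^{\pm1}$. Then $x^{-1}cy$ has length zero. If $x$ has the value $(p,f)$, this says precisely that $p$ is fixed by a certain element of $\hH$ determined by the labels. Replace $p$ by $p^*$, which does not change the value of $x^{-1}cy$. Since $x$ occurs nowhere else, we still have a solution. Declare $x$ passive, and take $x^{-1}cyU'$ and $V'$ as the sides.
\end{enumerate}
Each case preserves the invariant. The first two shorten an active variable and preserve $\omega$. So the process ends with all variables passive and $\omega\le3^k(3\ell+\rho)$.\qed

\section{A system with few cycles}\label{sec:few}
\subsection{Fixing the scales}
For a length $t$, let $\cV_t$ be the set of factors $v$ of length $t$ such that $d(v)\geq2$ or $v$ is a prefix of some $\sigma(X)$. A \emph{connection} is a pair $(e,v)$ such that $v\in\cV_t$ and $ev$ is a factor.

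Take an occurrence of $ev$ and move a window of length $t$ to the left from $v$, until it again shows a word $v'\in\cV_t$. Let $u$ be the word passed over, so that $v'$ is a prefix of $uv$. Factors outside $\cV_t$ have a unique left extension, which is present at each occurrence. So $u$ and $v'$ depend only on $(e,v)$. We call $|u|$ the \emph{length} of the connection.

By \eqref{eq:s} there are exactly $s(t)+|\cV_t|$ connections, and $|\cV_t|\le s(t)+2n$. If $s(t)\le40n$, these numbers are at most $82n$ and $42n$.

\begin{lemma}\label{lem:scale}
There is $E=O(n^3)$ with the following property. If $L\ge2$ is an integer and $N>\rho L^E$, then there are integers $a\ge\rho$, $r$, $t$ with $La\le r\le t/3$, $2t<N\le aL^E$, and such that:
\begin{enumerate}
\item no $\sigma(X)$ has length in $(a,2t]$;
\item $s(t)\le40n$, $s(2r)\le40n$, and $s(m)\ge s(t)$ for $a\le m\le t$;
\item no connection for $\cV_t$ has length in $(a,r]$.
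\end{enumerate}
\end{lemma}
\begin{proof}
Put $M=(8L)^{83n}$. Among $n+1$ consecutive intervals of the form $(z,zM^{44n}]$ just below $N$, one contains no length $|\sigma(X)|$. By Lemma~\ref{lem:cuts}, choose $t$ between a quarter and a half of its upper end with $s(t)\le40n$.

While some $m\in[t/M,t]$ has $s(m)<s(t)$, replace $t$ by $m$. Since $s\ge-n$, this happens at most $41n$ times, so $t/M\ge z$ at the end. The interval $[t/M,t]$ contains $82n+1$ disjoint intervals $(a,8La]$. One of them contains no length of a connection. Choose $2r\in[2La,4La]$ by Lemma~\ref{lem:cuts}.
\end{proof}

Assume $L>42n\beta$, fix $a,r,t$, and put $\cV=\cV_t$ and $b=42na$. A variable or connection is \emph{short} if its length is at most $a$, and \emph{long} otherwise. For a long variable $X$, let $v(X)\in\cV$ be the prefix of length $t$ of $\sigma(X)$.

\subsection{Items and relations}
The \emph{Rauzy graph} $R$ has the factors of length $2r$ as vertices. Each factor of length $2r+1$ is an edge from its prefix to its suffix, and it carries its middle letter. A factor $w$ with $|w|\ge2r$ defines a path $\pa w$ in $R$, which spells $w[r,|w|-r]$. The group $\hH$ acts on $R$, and reversing elements reverse its paths.

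For each $v\in\cV$ introduce a symbol $S_v$ with value $v[0,r]$. For each short connection introduce a symbol $U_{e,v}$ with value $u$. Add distinct symbols $\ov{S_v}$ and $\ov{U_{e,v}}$. Each connection gives one \emph{relation}:
\begin{align}
S_v&=\pa{u_r\,v[0,2r]} &&\text{if $(e,v)$ is long,}\label{eq:long}\\
U_{e,v}\,S_v&=S_{v'}\,\pa{v'[0,2r+|u|]}&&\text{if $(e,v)$ is short.}\label{eq:short}
\end{align}
Here $u_r$ is the suffix of length $r$ of $u$. We add the reversal of each relation as a separate relation.

We divide $R$ at the following vertices: those with in-degree or out-degree different from $1$; the ends of the paths in the relations; the ends of $\pa{\sigma(X)}$ for long $X$; and the window centered at the cut of each equation $X=YZ$ with $Y$ and $Z$ long. This set is $\hH$-invariant, and it divides $R$ into segments. A segment fixed by a reversing element has even length, and we divide it at its midpoint as well.

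The resulting segments, together with the new symbols, are the \emph{items}. The value $\sigma(x)$ of a segment $x$ is the path it spells. We read paths of $R$ between division vertices as words in items. The relations then form a system with the items as variables, and $\sigma$ is a graphical solution of it. Items of length at most $b$ are declared rigid.

\begin{lemma}\label{lem:items}
There are $O(n)$ items and relations, and the relations contain at most $B=2^{O(n)}$ symbols in total. No reversing element fixes an item. The stabilizer of a relation lies in $H$ and fixes each of its symbols.
\end{lemma}
\begin{proof}
The number of items is $O(n)$ by $s(2r)\le40n$, equation \eqref{eq:s} and its reversal. A path in a relation has length at most $r$ and comes from a factor. If it returns to a vertex after $p$ steps, some factor of length $2r+p$ has period $p$. So $p\ge2r/\beta$, and each item occurs at most $\beta$ times on the path. The second claim holds by construction. An element which fixes a relation lies in $H$ and fixes the word $ev$. Hence it fixes $u$, $v'$ and all symbols of the relation.
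\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\tau$ be a solution of the relations which agrees with $\sigma$ on rigid items. Put $\sigma_\tau(X)=\sigma(X)$ for short $X$, and
\begin{equation}\label{eq:new}
\sigma_\tau(X)=\tau\bigl(S_{v(X)}\;\pa{\sigma(X)}\;\ov{S_{v(\ov X)}}\bigr)
\end{equation}
for long $X$. Then $\sigma_\tau$ is a solution of $\cS$. For $\tau=\sigma$, the product \eqref{eq:new} spells $\sigma(X)$ without cancellation.
\end{lemma}
\begin{proof}
Equivariance and the last claim are clear. Consider $X=YZ$, and put $w=\sigma(X)$ and $m=|\sigma(Y)|$. If $Y$ and $Z$ are short, so is $X$, and nothing changes. By reversal we may therefore assume that $Z$ is long. Walk left in $w$ from the point $m$, where $v(Z)$ begins, through successive connections.

If $Y$ is short, we reach the start of $w$ through short connections. The relations \eqref{eq:short} give
\[\tau\bigl(S_{v(X)}\pa{w[0,m+2r]}\bigr)=\sigma(Y)\,\tau(S_{v(Z)}).\]
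Since $v(\ov X)=v(\ov Z)$, the equation follows.

Let $Y$ be long. Consecutive short connections cannot repeat a word of $\cV$. Otherwise a factor of length $t>\beta b$ would have a period at most $b$. So after a distance $D\le b$ we meet a long connection. Its relation \eqref{eq:long} and the preceding relations \eqref{eq:short} give
\[\tau\pa{w[m-D-r,\,m+2r]}=w[m-D,m]\;\tau(S_{v(Z)}).\]
The first $D$ edges of the path on the left end at the window centered at the cut. They form rigid items, so their value is $w[m-D,m]$. Cancelling it, we get $\tau\pa{w[m-r,m+2r]}=\tau(S_{v(Z)})$. By reversal, $\tau\pa{w[m-2r,m+r]}=\tau(\ov{S_{v(\ov Y)}})$. The equation now follows from
\[\pa w=\pa{\sigma(Y)}\,\pa{w[m-2r,m+r]}\,\pa{w[m-r,m+2r]}\,\pa{\sigma(Z)}.\qedhere\]
\end{proof}

\subsection{Counting cycles}
Let $\Lambda$ be the multigraph whose vertices are the letter positions in the values $\sigma(x)$ of all items $x$. Each relation contributes one edge for each pair of letters which it links. Let $\chi_1$ be the cycle rank of $\Lambda$: the number of edges, minus the number of vertices, plus the number of components.

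\begin{lemma}\label{lem:cycles}
We have $\chi_1=O(nb)$.
\end{lemma}
\begin{proof}
The graph has at least $c(2r+1)+2|\cV|r$ vertices and at most $2(s(t)+|\cV|)(r+a)$ edges. By Lemma~\ref{lem:scale}(2),
\[c(2r+1)\ge(2r+1-a)\,s(t)\ge2r\,s(t)-40na.\]
So the number of edges exceeds the number of vertices by at most $O(na)$.

To count components, apply Lemma~\ref{lem:pieces} to the relations. The resulting solution lengthens no item. By Lemma~\ref{lem:transfer} and minimality, it shortens no item occurring in \eqref{eq:new}. So all pieces have length at most $\rho$ in the segments, and in $S_v$ when $v$ is a prefix of some $\sigma(X)$.

For any other $v\in\cV$, take an occurrence as close as possible to the start of a variable, and let $e$ be the letter before it. The relation of $(e,v)$ matches each piece of $S_v$ with a piece of a segment or of $S_{v'}$, and $v'$ occurs closer to the start. By induction, all pieces have length at most $\rho$. By the last claim of Lemma~\ref{lem:pieces}, every component of $\Lambda$ meets the first $\rho$ letters of an item or meets a rigid item. So there are $O(nb)$ components.
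\end{proof}

\section{Putting it all together}\label{sec:all}
Let $k=O(n)$ be the bound on the number of items. Let $K=2^{\kappa(n)}$, where $\kappa$ is a polynomial which is large enough for the estimates below. Note that $k$, $B$ and $\beta$ do not depend on $K$. Put $L=43nK^{k+1}$, and suppose that $N>\rho L^E$. We derive a contradiction.

There is $\theta=bK^j$ with $0\le j\le k$ such that no item has length in $(\theta,K\theta]$. Call an item \emph{small} if its length is at most $\theta$, and \emph{large} otherwise. Rigid items are small. Every $S_v$ is large, since $r>K\theta$.

\subsection{Removing relations}
While some large item $x$ occurs exactly once in the remaining relations, remove the $\hH$-orbit of the relation containing it. Call $x$ the \emph{pivot} of that relation.

The pivot and its relation have the same stabilizer, and no other translate of $x$ occurs in the relation. Indeed, if $g(x)$ occurs in it, then $g$ fixes the relation, by uniqueness, and so fixes $x$ by Lemma~\ref{lem:items}.

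The relations which remain at the end form the \emph{core}.

\begin{lemma}\label{lem:core}
A large item which occurs in the core occurs there exactly twice, and its stabilizer fixes both occurrences.
\end{lemma}
\begin{proof}
Let $\deg x$ be the number of occurrences of $x$ in the core. Let $\Lambda_0$ be the subgraph of $\Lambda$ formed by the edges of the core. Its cycle rank is at most $\chi_1$. Counting its edges and vertices gives
\[\sum_{\deg x>0}\Bigl(\frac{\deg x}2-1\Bigr)|\sigma(x)|\le\chi_1=O(n\theta).\]
Small items contribute at least $-k\theta/2$, and large items contribute nonnegatively. A large item with $\deg x\ge3$ would contribute more than $K\theta/2$, which is impossible.

Delete from $\Lambda_0$, as a topological space, the vertices belonging to small items. What remains consists of at most $B\theta$ open arcs and at most $\chi_1$ circles. Suppose that $f\in H$ fixes a large item $x$ and exchanges its two occurrences. Then $f$ fixes each position of $x$, and acts as a reflection on the arc or circle through it. A reflection has at most two fixed points. Hence $|\sigma(x)|\le2(B\theta+\chi_1)<K\theta$, a contradiction.
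\end{proof}

\subsection{A shorter solution}\label{sec:shorter}
We define a solution $\tau$ of the relations which agrees with $\sigma$ on all small items.

Call two relations of the core adjacent if they share a large item or are reversals of each other. By Lemmas~\ref{lem:items} and~\ref{lem:core}, all relations and large items in one connected component have the same stabilizer $J\le H$. Take one component from each $\hH$-orbit. Inside it, choose representatives for the $\hH$-orbits of its relations and of its large items.

Each large symbol in a chosen relation is $f(x)$ or $f(\ov x)$, where $x$ is a chosen item and $f$ normalizes $J$. By Lemma~\ref{lem:core}, each chosen item appears in this way exactly twice. All values involved are paths in the fixed subgraph $\Gamma^J$. So the chosen relations form a quadratic system for $\Gamma^J$ and the normalizer of $J$. Its constants are the values of the small items and have total length at most $B\theta$. It has a graphical solution.

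There are only finitely many subgroups $J$. So Proposition~\ref{prop:quad} gives a solution of length $2^{\poly(n)}\theta$. Its values are fixed by $J$, so it extends equivariantly. This defines $\tau$ on the core.

A large item is \emph{idle} if it is neither in the core nor a translate of a pivot. For idle $x$ put $\tau(x)=\sigma(x)^*$. Finally, go through the removed orbits in reverse order, and solve each relation for its pivot. The other symbols of that relation already have values. These values are fixed by the stabilizer of the pivot, so the new value extends equivariantly. Each of these $O(n)$ steps multiplies the maximal length by at most $B$.

Thus $|\tau(x)|\le2^{\poly(n)}\theta$ for all large $x$, with a polynomial independent of $K$. For sufficiently large $\kappa$ this is less than $K\theta$. By Lemma~\ref{lem:transfer}, the solution $\sigma_\tau$ of $\cS$ is strictly shorter than $\sigma$ on every long variable, and equal to it on the others. This contradicts minimality. Hence $N\le\rho L^E=2^{\poly(n)}$, and Theorem~\ref{thm:main} is proved.\qed

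\section{Part 2: Virtually free and hyperbolic groups}\label{sec:vf}
\begin{theorem}\label{thm:vf}
Fix a finitely generated virtually free group $G$ and a homomorphism $\mu$ from $G$ to a finite group. Consider formulae built with $\wedge$ and $\vee$ from equations over $G$ and constraints $\mu(X)=g$. Constants may be given by SLPs. A satisfiable formula of size $n$ has a solution of word length $2^{\poly(n)}$. Satisfiability is in $\NP$, and it is $\NP$-complete if $G\ne1$.
\end{theorem}
\begin{proof}
The group $G$ acts on a tree $T$ without inversions, with finite stabilizers and finite quotient \cite{KPS}. Choose a free normal subgroup $F\le\ker\mu$ of finite index. It acts freely on $T$. Put $\Gamma=F\backslash T$ and $H=G/F$, and fix a vertex $\tilde o$ of $T$ with image $o$.

Map $g\in G$ to $(p,gF)$, where $p$ is the image of the geodesic from $\tilde o$ to $g\tilde o$. By path lifting, this is a bijection onto the pairs $(p,f)$ in which $p$ is a reduced path from $o$ to $f(o)$. It respects the product $(p,f)(p',f')=(p\,f(p'),ff')$, and $|p|$ is comparable with the word length of $g$.

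Replace the rules of the SLPs by equations. Guess which atoms hold, and guess the image in $H$ of each variable. Check the constraints and the $H$-components of the equations. The path components form an input system of linear size, and Theorem~\ref{thm:main} applies.

For hardness fix $g\ne1$. In a formula in conjunctive normal form, replace the literals $x$ and $\neg x$ by $X=g$ and $X=1$.
\end{proof}

This covers equations in a nonabelian free group $F$ twisted by any fixed set of automorphisms which generates a finite subgroup of $\mathrm{Out}(F)$. As in \cite{DG}, take for $G$ the preimage of that subgroup in $\mathrm{Aut}(F)$, and constrain the variables to $\mathrm{Inn}(F)$.

\begin{corollary}\label{cor:hyp}
The Diophantine problem of every hyperbolic group $G$ is in $\NP$. A solvable system of size $n$ has a solution of word length $2^{\poly(n)}$.
\end{corollary}
\begin{proof}
We use the canonical representatives of \cite{RS} and \cite[Sect.~9]{DG}, with the linear bounds recorded in \cite{CE}. They provide a finitely generated virtually free group $V$ and an epimorphism $\pi\colon V\to G$ with the following property. If elements $g_i$ satisfy $q$ equations of the form $g_ig_j=g_l$, then they have preimages $v_i$, of length $O(q)$ when $g_i$ is a generator or trivial, such that for each equation
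\[v_i=xc_1y,\qquad v_j=y^{-1}c_2z,\qquad v_l=xc_3z\]
for some $x,y,z\in V$ and some $c_1,c_2,c_3\in V$ of length $O(q)$ with $\pi(c_1c_2)=\pi(c_3)$.

Triangulate the system. Guess the $c_i$ and the preimages of the constants, and check their images by Dehn's algorithm. The displayed equations form a system over $V$ of size $O(n^2)$, and each of its solutions projects to a solution in $G$. Apply Theorem~\ref{thm:vf}.
\end{proof}

\section{Inequations in free groups}
\begin{theorem}\label{thm:ineq}
Let $F\neq1$ be a finitely generated free group. A satisfiable Boolean combination of equations over $F$ of size $n$ has a solution of length $2^{\poly(n)}$. The existential theory of $F$ is $\NP$-complete.
\end{theorem}

Let $\Gamma$ be a rose and $H=1$. After guessing the truth values of the atoms and adding variables, we have a system in which certain variables must be nontrivial. Call a solution \emph{good} if they are. We choose $\sigma$ minimal among good solutions.

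Lemmas~\ref{lem:cuts}, \ref{lem:period} and~\ref{lem:cycles} remain valid, because the modifications in their proofs turn nonempty reduced words into nonempty reduced words. It remains to choose $\tau$ in Section~\ref{sec:shorter} so that $\sigma_\tau$ is good. Below, all polynomials are independent of $K$.

\subsection{A family of solutions}
Consider a connected quadratic system from the core. In its state, insert a coefficient letter with trivial value at one corner of each interior vertex. Now all vertices lie on the boundary of the surface $\Sigma$, and the variables are arcs which cut $\Sigma$ into discs. A solution is a homomorphism from the fundamental groupoid to $F$ with prescribed boundary values. So the mapping class group $\Mod(\Sigma)$, relative to the boundary, acts on the solutions.

We use the following classical generators. If $\Sigma$ is orientable, $\Mod(\Sigma)$ is generated by an explicit finite set of Dehn twists \cite[Sects.~4.4, 9.3]{FM}. Otherwise it is generated by an explicit finite set of Dehn twists and at most one crosscap slide $\varepsilon$, whose square is a Dehn twist \cite{KO}. The curves of these twists, and the images of arcs under $\varepsilon$, cross the arcs of a standard polygon for $\Sigma$ polynomially often. Such a polygon is $\poly(n)$ slides away from our state. Hence the listed twists, their conjugates by $\varepsilon$, and $\varepsilon^2$ are twists about curves of length $2^{\poly(n)}$ in our letters. They generate a subgroup $P_\Sigma$ of index at most two.

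Run the process of Section~\ref{sec:process}, but keep the value of $x$ in case (3). In that case $y=x$ and $c$ has trivial value. The passive word $x^{-1}cx$ is never broken up afterwards, so $x$ may be given any value. Call such $x$ \emph{free}. All other variables end with length $2^{\poly(n)}\theta$.

The slides of this process, and the short sequence of slides from Lemma~\ref{lem:diam}, give two arc systems on $\Sigma$ with the same state. These differ by an element of $\Mod(\Sigma)$, which lies in $P_\Sigma$ or in $\varepsilon P_\Sigma$.

Call a map \emph{bounded} if it is given by words of length $2^{\poly(n)}$ in its arguments and in constants of length $2^{\poly(n)}\theta$. Let $P$ be the product of the groups $P_\Sigma$. Absorbing the factors $\varepsilon$, we obtain two bounded maps. The first, $h$, takes a tuple $y$ of values for the idle items and free variables, and returns the idle values together with a solution on each surface. The second, $\Psi$, extends such data to a solution $\tau$ of the relations, as in Section~\ref{sec:shorter}. We have
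\begin{equation}\label{eq:family}
\sigma=\Psi\bigl(h(y^\circ)\cdot\varphi\bigr)\qquad\text{for some $y^\circ$ and some $\varphi\in P$.}
\end{equation}

A \emph{move} is one of the generating twists of $P$, or the multiplication of one entry of $y$ by a generator of $F$. The $i$-th power of a move $T$ acts on a tuple by a bounded map in that tuple and in $z^{\pm i}$. Here $z\in F$ is the value of the curve of $T$, or the generator.

The next argument is the usual one for groups generated by connected subgroups.

\begin{lemma}\label{lem:zar}
There are $d=O(n)$ moves $T_1,\dots,T_d$, those on $y$ coming first, and integers $i_1,\dots,i_d$ with the following property. Starting from $y=(1,\dots,1)$, apply the powers $T_j^{i_j}$ in order, with $h$ between the two kinds of moves and $\Psi$ at the end. The resulting $\tau$ gives a good solution $\sigma_\tau$.
\end{lemma}
\begin{proof}
Embed $F$ in $\SL(2,\mathbb C)$ so that all nontrivial elements are diagonalizable. Then the Zariski closure of every cyclic subgroup of $F$ is a point or a torus. So for every tuple $g$ over $F$ on which $T$ acts, the orbit $gT^\Z$ has irreducible closure.

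If a set $W$ of such tuples has irreducible closure, so has $WT^\Z$. Indeed, let a product of two polynomials vanish on $WT^\Z$. For each $g\in W$, one of them vanishes on all of $gT^\Z$. These are two closed conditions on $g$, so one of them holds throughout $W$.

If the closure of $W$ is not invariant under a move $T$, then passing to $WT^\Z$ increases its dimension. Our tuples have $O(n)$ entries, so this can happen only $O(n)$ times. Apply this first to the moves on $y$, starting from a single point. The closure then contains $y^\circ$. Apply $h$, and continue with the twists. By \eqref{eq:family}, the final closure contains a preimage of $\sigma$ under $\Psi$. Being good is an open condition, so it holds at some point of the family itself.
\end{proof}

\subsection{Small exponents}
The following lemma is a quantitative form of Baumslag's lemma \cite{Bau}.

\begin{lemma}\label{lem:zeros}
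Let $z\in F$. Let $w(i)\in F$ be computed by an SLP of size $m$ from elements of $F$ and from $z^{\pm i}$. If $w(i)\ne1$ for some $i$, then $w(i)=1$ for only $O(m)$ integers $i$.
\end{lemma}
\begin{proof}
Assume $z\neq1$, and let $C$ be its centralizer. Replace $z^i$ by a letter $\zeta$ which commutes with $C$. Each nonterminal then has a form $g_0\zeta^{k_1}g_1\cdots\zeta^{k_l}g_l$, with all $k_j\ne0$ and with $g_j\notin C$ for $0<j<l$. The form of a product arises by cancelling at the junction. This creates at most two new triples $(g_{j-1},k_j,g_j)$, where we also record whether a triple is first or last. So the form of $w$ has $O(m)$ distinct triples. If $l=0$, then $w(i)$ is constant.

Otherwise let $\alpha$ be the axis of $z$ in the Cayley tree. Put $\alpha_0=\{1\}$, $\alpha_{l+1}=\{w(i)\}$, and $\alpha_j=g_0z^{k_1i}\cdots g_{j-1}\alpha$ for $1\le j\le l$. For $g\notin C$, the projection of $g\alpha$ to $\alpha$ is at most twice as long as the translation length of $z$. Up to a translation, the projections of $\alpha_{j-1}$ and $\alpha_{j+1}$ to $\alpha_j$ are therefore two such short segments determined by the $j$-th triple, the second shifted by $z^{k_ji}$. They meet for at most five values of $i$.

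Outside $O(m)$ values of $i$, they are disjoint for all $j$. By induction on $j$, the projection of $1$ to $\alpha_j$ then lies in the projection of $\alpha_{j-1}$. For $j=l$ this gives $w(i)\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
We first compress the words \eqref{eq:new} over the items. Let $W_{\gamma,j}$ be the word of complete items on the path $\pa{w_{\gamma,j}}$. For $2^j\ge8r$, cover $w_{\gamma,j+1}$ by $O(1)$ factors of length at most $2^j$, with consecutive overlaps of length $2r$. By Lemma~\ref{lem:cuts}, $W_{\gamma,j+1}$ is a product of $O(1)$ single items and $O(1)$ factors of words $W_{\gamma',j}$. At the lowest level the words have $O(\beta k)$ symbols, as in Lemma~\ref{lem:items}. There are $\poly(n)\log K$ levels, since $N\le aL^E$. So the words \eqref{eq:new} have SLPs of size $2^{\poly(n)}(\log K)^{O(1)}$.

Take the exponents from Lemma~\ref{lem:zar}, and replace them one at a time, from $i_d$ down to $i_1$. Suppose that the exponents after $i_j$ have absolute value at most $I$. As a function of $i_j$, each $\sigma_\tau(X)$ is then computed by an SLP as in Lemma~\ref{lem:zeros}, of size $2^{\poly(n)}(\log K+\log I)^{O(1)}$. The earlier exponents affect only the constants and $z$. So for a suitable $I=2^{\poly(n)}(\log K)^{O(1)}$, we can choose $|i_j|\le I$ and keep the solution good.

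At the end, all large items have length at most $(2^{\poly(n)}I)^{d+1}\theta$. This is less than $K\theta$ if the polynomial $\kappa$ is large enough. As before, this contradicts minimality, so $N\le2^{\poly(n)}$. Equations and inequations can both be checked on SLPs, which gives membership in $\NP$. Hardness follows from Theorem~\ref{thm:vf}.
\end{proof}

\section{$\SL(2,\Z)$}\label{sec:sl}
By Gurevich and Schupp \cite{GS}, a matrix in $\SL(2,\Z)$ with entries in binary can be written in polynomial time as a product of powers of two fixed generators, with exponents in binary. Such a product has an SLP of polynomial size. Theorem~\ref{thm:vf} therefore gives the following.

\begin{corollary}
Solvability of systems of equations over $\SL(2,\Z)$, with constants given as matrices in binary, is in $\NP$. This remains true if the unknowns are subject to congruence conditions modulo a fixed integer.
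\end{corollary}

\end{document}
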